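\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\hess}{\operatorname{hess}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\TO}{\mathrm{Top}/\mathrm{O}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Positive Curvature on Exotic Projective Spaces]
{Positive Curvature on Exotic Complex Projective Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
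\subjclass[2020]{Primary 53C20; Secondary 57R55}
\keywords{positive curvature, exotic smooth structure, warped connection metric,
diameter rigidity}

\begin{abstract}
We answer the question of whether an exotic complex projective space can have positive
sectional curvature. Every smooth manifold homeomorphic to $\CP^4$ admits such a metric,
and a smooth manifold homeomorphic to $\CP^5$ admits one exactly when its
$\alpha$-invariant vanishes. The metrics can be chosen with curvature at least $1$ and
diameter arbitrarily close to $\pi/2$, so the diameter rigidity theorem is not
differentiably stable. We also find a positively curved metric on $S^9$ which is invariant
under a nonlinear free circle action. The main step uses warped connection metrics to join
the round metric on a sphere, through metrics of positive curvature, to its pull-back by an
exotic diffeomorphism.
\end{abstract}

\maketitle

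\section{Introduction}

A long-standing question about positive sectional curvature is whether it determines the
smooth structure of the rank one symmetric spaces. For spheres the answer is now known to
be no. He, Liu and Yau recently constructed positively curved metrics on all homotopy
$7$-spheres~\cite{HLY}, and their method has been carried to other
dimensions~\cite{DHZ,GG1,GG2}. In particular, Galaz-Garc\'ia treated the exotic $8$-sphere
and the homotopy $10$-spheres of order three~\cite{GG1}. These results do not decide the
question for the simply connected projective spaces, because positive curvature does not
pass to connected sums. We know of no earlier example of an exotic $\CP^l$ with even
nonnegative curvature. None is a biquotient~\cite{KZ}.

The first exotic smooth structure on $\CP^l$ with $l\geq 3$ occurs when $l=4$. Our first
result decides which smooth structures admit positive curvature in this case and the next.
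Recall that a closed spin $10$-manifold $M$ has an invariant $\alpha(M)\in\Z_2$, which
vanishes if $M$ has positive scalar curvature~\cite{Hi}.

\begin{thA}
Let $M$ be a smooth manifold which is either homeomorphic to $\CP^4$, or homeomorphic to
$\CP^5$ with $\alpha(M)=0$. Then for every $\eps>0$, $M$ admits a metric with
$$\sec\geq 1\qquad\text{and}\qquad \diam(M)>\frac{\pi}{2}-\eps.$$
\end{thA}

We make some remarks on the scope of this theorem.
\begin{itemize}
\item
It applies to $\CP^4\#\Sigma^8$, where $\Sigma^8$ is the exotic $8$-sphere, and to
$\CP^5\#\Sigma^{10}$, where $\Sigma^{10}$ has order three. Neither is diffeomorphic to a
standard projective space, by a theorem of Kawakubo~\cite{Ka}.

\item
The hypothesis on $\alpha$ is necessary. Thus a smooth manifold homeomorphic to $\CP^4$ or
$\CP^5$ admits positive sectional curvature if and only if it admits positive scalar
curvature. We do not know whether this holds for $\CP^l$ with $l\geq 6$.

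\item
The bound on the diameter is optimal. The diameter rigidity theorem of Gromoll, Grove and
Wilking~\cite{GrGr,Wi} says that a closed simply connected manifold with $\sec\geq1$ and
diameter $\geq\pi/2$ is homeomorphic to a sphere or isometric to a rank one symmetric
space. Durumeric studied diameters close to $\pi/2$ under further bounds on the
geometry~\cite{Du}. Theorem A shows that, without such bounds, $\pi/2$ cannot be replaced
by any smaller constant, even if ``isometric'' is weakened to ``diffeomorphic'' and the
dimension is fixed.
\end{itemize}

Our metrics are quotients of positively curved metrics on circle bundles. This yields an
exotic Hopf fibration of a standard sphere.

\begin{thB}
The standard sphere $S^9$ admits a metric of positive curvature and a free isometric circle
action whose orbit space is $\CP^4\#\Sigma^8$. This action is not smoothly conjugate to a
linear action.
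\end{thB}

Both theorems come from a statement about the space of positively curved metrics on a
sphere. Let $W$ be an orthogonal representation of the group $S^3$ of unit quaternions,
with unit sphere $S(W)$. Call a smooth map $\theta:S(W)\to S^3$ \emph{equivariant} if
$\theta(gx)=g\theta(x)g^{-1}$ for all $g$ and $x$. For such a map,
$$f_\theta(x)=\theta(x)^{-1}x$$
is a diffeomorphism of $S(W)$, with inverse $f_{\theta^{-1}}$. It need not be isotopic to
an isometry.

\begin{thC}
Suppose that $S^3$ fixes a nonzero vector of $W$, and let $\theta:S(W)\to S^3$ be
equivariant. Then the round metric on $S(W)$ is joined to its pull-back under $f_\theta$ by
a smooth path of metrics of positive curvature.
\end{thC}

Theorem C is related to earlier work as follows.
\begin{itemize}
\item
The key idea is Tapp's~\cite[Theorem C]{Ta}. He showed that when the small fibers of a
connection metric are warped, the hessian of the warping enters the inequality for positive
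curvature next to the square of the curvature of the connection. So a large hessian can
take the place of fatness. We use this to move a connection along an arbitrary path, inside
a region where the hessian is large.

\item
On a closed base the hessian cannot be positive everywhere. To get around this we divide
by a second action of $S^3$, and ask for positive curvature only on planes orthogonal to
its orbits. This device, and its combination with small warped fibers, are taken from the
two-disk construction of~\cite{HLY}, as developed in~\cite{DHZ,GG1}. Those papers produce
one metric on an exotic sphere. We work one dimension lower, on a trivial bundle, and
obtain a path of metrics on the standard sphere. It is the path which can be inserted into
a projective space. We prove all of the curvature estimates that we need.

\item
Theorem C gives an $S^7$-bundle over the circle which has positively curved fibers and is
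not the sphere bundle of a vector bundle. This is impossible if the fibers are strictly
quarter-pinched~\cite{FGKO}.
\end{itemize}

The paper is arranged as follows. Section 2 contains a curvature estimate for warped
connection metrics and a description of the exotic spheres that we use. Theorem C is proven
in Section 3. In Section 4 we turn a path of positively curved metrics on a sphere into a
positively curved manifold two dimensions higher, which carries a free circle action. In
Section 5 we deduce Theorems A and B. The case of $\CP^5$ requires applying the
construction of Section 4 to its own output.


\section{Background: Warped connection metrics and twisted spheres}

Write $k(E_1,E_2)=\lb R(E_1,E_2)E_2,E_1\rb$ for the unnormalized sectional curvature.
Let $(Y,g_Y)$ be a closed manifold with $\sec\geq\kappa>0$, on which a compact group acts
by isometries. Let $E\to B$ be a bundle with fiber $Y$ and this structure group. A metric
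on $B$, a connection, and a function $r:B\to(0,1]$ determine a \emph{warped connection
metric} on $E$. For this metric the projection is a Riemannian submersion, the horizontal
spaces are those of the connection, and the fiber over $p$ has metric $r(p)^2g_Y$. Let
$\Omega$ denote the curvature of the connection.

For horizontal vectors $X,Z$ and vertical vectors $U,V$, the bivector $(X+U)\wedge(Z+V)$
has the three orthogonal components
$$\sigma_0=X\wedge Z,\qquad \sigma_1=X\otimes V-Z\otimes U,\qquad \sigma_2=U\wedge V.$$
If $h$ is a symmetric form on $TB$, we write
$$h(\sigma_1)=h(X,X)|V|^2-2h(X,Z)\lb U,V\rb+h(Z,Z)|U|^2.$$
The following lemma is a crude form of the inequality in~\cite[Theorem C]{Ta}.

\begin{lem}\label{L:warp}
For a warped connection metric,
\begin{align*}
k(X+U,Z+V)\geq{}& k_B(X,Z)-\frac1r\hess_r(\sigma_1)
   +\frac{\kappa-|\nabla r|^2}{r^2}|\sigma_2|^2\\
 &-C\big(r^2|\sigma_0|^2+r|\sigma_0||\sigma_1|+r^2|\sigma_1|^2
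   +|\sigma_0||\sigma_2|+r|\sigma_1||\sigma_2|\big).
\end{align*}
The constant $C$ depends only on the action on $(Y,g_Y)$, on $\dim B$, and on upper bounds
for $|\Omega|$, $|\nabla\Omega|$ and $|\nabla\log r|$. On the closure of an open set where
$\Omega=0$, one can take $C=0$.
\end{lem}

\begin{proof}
We use O'Neill's formulas~\cite[9.28]{Be}. The fibers are umbilic, with
$T_UV=-\lb U,V\rb\nabla\log r$. For basic fields $X,Z$, the restriction of $A_XZ$ to a
fiber is the Killing field of $-\frac12\Omega(X,Z)$. Therefore, on unit vectors, $A$ and
its horizontal covariant derivatives are $O(r)$. The covariant derivative of a Killing
field is a skew-symmetric endomorphism which does not change when the fiber is rescaled.
Hence
$$\lb (D_UA)_XZ,V\rb=b(X,Z;U,V)+O(r^2),$$
where $b$ is bounded, and is skew-symmetric both in $X,Z$ and in $U,V$. Finally, the
horizontal part of $(D_{U'}T)_UV$ is $-\lb U,V\rb A_{\nabla\log r}U'$, which is $O(r)$.

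Now sort the components of $R$ by the number of vertical arguments. With none, we get the
curvature of $B$, up to $O(r^2)$. With one or three, we get $O(r)$. With four, the Gauss
equation gives at least the third term in the lemma. With two, the components $R(X,Z,U,V)$
are bounded, and
$$\lb R(X,U)V,Z\rb=-\frac1r\hess_r(X,Z)\lb U,V\rb\pm b(X,Z;U,V)+O(r^2).$$
Expand $k(X+U,Z+V)$ as a quadratic form in $\sigma_0+\sigma_1+\sigma_2$. By its
skew-symmetries, $b$ contributes only a multiple of $b(X,Z;U,V)$, which is
$O(|\sigma_0||\sigma_2|)$. This proves the inequality. All of the error terms vanish when
$A=0$.
\end{proof}

We turn to the topology. Let $\Theta_n$ be the group of oriented homotopy $n$-spheres, so
that $\Theta_8=\Z_2$ and $\Theta_{10}=\Z_6$~\cite{KM}. Let $S^3$ act trivially on $\R^j$,
by left multiplication on $\Q$, and by conjugation on $\operatorname{Im}\Q$. Set
$$W_8=\R\oplus\Q\oplus\operatorname{Im}\Q,\qquad
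  W_{10}=\R^3\oplus\Q\oplus\operatorname{Im}\Q.$$

\begin{theorem}[Speran\c{c}a~\cite{Sp}]\label{T:Sp}
For $n=8$ and $n=10$ there is a principal $S^3$-bundle $P\to S(\R\oplus W_n)$, together
with a second free action of $S^3$ on $P$, which commutes with the principal action and
covers the linear action on the base. The quotient of $P$ by the second action is the
exotic sphere when $n=8$, and is an element of order three in $\Theta_{10}$ when $n=10$.
\end{theorem}

The next lemma is a standard reformulation; compare~\cite{Sp,GG1}.

\begin{lem}\label{L:twist}
Every element of $\Theta_8$, and every element of the subgroup $\Z_3\subset\Theta_{10}$,
has the form $D(W_n)\cup_{f_\theta}D(W_n)$ for some equivariant $\theta:S(W_n)\to S^3$.
\end{lem}

\begin{proof}
The poles $(\pm1,0)$ of the base in Theorem~\ref{T:Sp} are fixed points. On the fiber over
a pole, the second action is given by an injective homomorphism $S^3\to S^3$, which must be
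an inner automorphism. So for a suitable identification of this fiber with $S^3$, the
action is left multiplication. Radial parallel transport for an invariant connection then
identifies the part of $P$ over each hemisphere with $D(W_n)\times S^3$, in such a way
that the second action is $g(x,h)=(gx,gh)$. The transition map is
$(x,h)\mapsto(x,\theta(x)h)$, and it commutes with this action, so $\theta$ is equivariant.
The quotient of each half is identified with $D(W_n)$ by $(x,h)\mapsto h^{-1}x$, and the
transition map becomes $f_\theta$. The inverse element of $\Theta_n$ is obtained from
$\theta^{-1}$, and the trivial element from $\theta=1$.
\end{proof}


\section{Proof of Theorem C}

\begin{proof}[Proof of Theorem C]
We may assume that the action on $W$ is nontrivial, since otherwise $f_\theta$ is the
identity. Write $W=\R\oplus W'$, where $\R$ is fixed, and use polar coordinates
$(u,x)\in[0,\pi]\times S(W')$ on $S(W)$. Let $c$ be the largest operator norm on $W'$ of a
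unit vector in the Lie algebra of $S^3$.

Let $B$ be the sphere with metric
$$g_B=dt^2+F(t)^2g_{S(W')},\qquad 0\leq t\leq T.$$
The function $F$ and the length $T>\pi/3$ will be chosen below, with $F=\sin t$ on
$[0,\pi/3]$. We identify $B$ with $S(W)$ by $u=\pi t/T$, and we call the region
$\pi/6\leq t\leq\pi/4$ the \emph{band}. Choose a smooth function
$\varrho:[0,\infty)\to[0,\pi]$ which equals $0$ on $[0,\pi/6]$ and $\pi$ on
$[\pi/4,\infty)$, and define
$$\bar\theta(t,x)=\theta(\varrho(t),x).$$
Interpolating linearly between $u$ and $\varrho$ joins $\theta$ to $\bar\theta$ through
smooth equivariant maps. Hence $f_\theta$ is isotopic to $f=f_{\bar\theta}$, and it is
enough to prove the theorem for $f$. Notice that $\bar\theta$ is locally constant outside
of the band.

On the trivial principal bundle $P=B\times S^3$, consider the free action
$g\star(x,h)=(gx,gh)$, with quotient map $q(x,h)=h^{-1}x$. The gauge transformation
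$\Gamma(x,h)=(x,\bar\theta(x)h)$ commutes with $\star$, and satisfies
$q\circ\Gamma=f\circ q$. Define connections
$$\omega_0=h^{-1}dh,\qquad \omega_s=(1-s)\omega_0+s\,\Gamma^*\omega_0
   \qquad(0\leq s\leq1).$$
They are $\star$-invariant, and they all equal $\omega_0$ outside of the band. For a
function $\varphi(t)\geq0$ and a small number $r_0>0$, define $r\leq r_0$ by
$$r^{-2}=r_0^{-2}+2\varphi.$$
Then
\begin{equation}\label{E:hess}
\nabla r=-r^3\nabla\varphi,\qquad
-\frac1r\hess_r=r^2\big(\hess_\varphi-3r^2d\varphi^2\big).
\end{equation}
The warped connection metric $G_s=g_B+r^2|\omega_s|^2$ on $P$ is $\star$-invariant. Let
$g_s$ be the metric on $S(W)$ for which $q$ is a Riemannian submersion. Since
$G_1=\Gamma^*G_0$, we have
\begin{equation}\label{E:ends}
g_1=f^*g_0.
\end{equation}

We now choose $\varphi$ and $F$. Let $C$ be a constant for which Lemma~\ref{L:warp} holds
on the band, for every $\omega_s$ and every $r$ with $|\nabla\log r|\leq1$. It does not
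depend on the choices which remain to be made. Put $\Lambda=2(C^2+C+2)$. Define $\varphi$
on $[0,\pi/3]$ so that $\varphi=\Lambda(1-\cos t)$ on $[0,\pi/4]$, $\varphi''\geq0$
throughout, and $\varphi'$ equals a constant $\Phi$ near $\pi/3$. Next choose
$\nu,\eta>0$ with
\begin{equation}\label{E:constants}
\nu\leq\tfrac14,\qquad 16c^2\Phi\nu\leq1,\qquad 4c^2\Phi\eta^3\leq\nu.
\end{equation}
Extend $F$ beyond $\pi/3$ so that:
\begin{enumerate}
\item $F\leq1$ and $F''<0$ on $(0,T)$;
\item $B$ is a round spherical cap near $t=T$;
\item $F\leq\eta$ wherever $F'\leq-\nu$.
\end{enumerate}
To do this, let $F'$ drop quickly to $-\nu/2$, keep it above $-\nu$ until $F<\eta$, and
then close up with a small cap. The manifold $B$ has positive curvature. Finally, let
$\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, with
$|\chi'|\leq2$. For $t\geq\pi/3$, define $\varphi$ by
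$$\varphi'=\Phi\,\chi(-F'/\nu).$$
Then $\varphi$ is a smooth function on $B$, it is constant near $t=T$, and
$0\leq\varphi'\leq\Phi$.

\begin{claim}\label{C:band}
If $r_0$ is small, then each $G_s$ has positive curvature over the band.
\end{claim}

\begin{proof}[Proof of Claim~\ref{C:band}]
On the band, $B$ has curvature $1$ and
$\hess_\varphi=\Lambda\cos t\cdot g_B\geq\frac{\Lambda}{2}g_B$. For small $r_0$ we have
$|\nabla\log r|\leq1$. Combine Lemma~\ref{L:warp} and~\eqref{E:hess} with the inequalities
\begin{gather*}
Cr|\sigma_0||\sigma_1|\leq\tfrac14|\sigma_0|^2+C^2r^2|\sigma_1|^2,\qquad
C|\sigma_0||\sigma_2|\leq\tfrac14|\sigma_0|^2+C^2|\sigma_2|^2,\\
Cr|\sigma_1||\sigma_2|\leq r^2|\sigma_1|^2+C^2|\sigma_2|^2.
\end{gather*}
By the choice of $\Lambda$, the result is
$$k\geq\big(\tfrac12-Cr^2\big)|\sigma_0|^2+r^2\big(1-3r^2\Lambda^2\big)|\sigma_1|^2
  +\Big(\frac{1-|\nabla r|^2}{r^2}-2C^2\Big)|\sigma_2|^2.$$
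All three coefficients are positive when $r_0$ is small.
\end{proof}

\begin{claim}\label{C:flat}
If $r_0$ is small, then for the metric $G_0$, every plane orthogonal to a $\star$-orbit has
positive curvature. With the same $r_0$, this remains true when $\varphi$ is replaced by
$\lambda\varphi$, for any $\lambda\in[0,1]$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{C:flat}]
The metric $G_0$ is a warped product. For a unit vector $K$ in the Lie algebra, the Killing
field of $\star$ is $(K^*,Kh)$, where $K^*$ is orthogonal to $\partial_t$ and
$|K^*|\leq cF$. A vector $(X,vh)$ is orthogonal to the orbit exactly when
$\lb X,K^*\rb+r^2\lb v,K\rb=0$ for all $K$. So the orthogonal complement of the orbit is
the graph of a linear map $L$ from $TB$ to the vertical space, with
$$L\partial_t=0,\qquad \|L\|\leq cF/r.$$
At the two poles $L=0$, and the claim follows from Lemma~\ref{L:warp}. Elsewhere, a plane
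in the graph is spanned by $X+LX$ and $Z+LZ$, where $X=x_0\partial_t+X'$ and $Z$ are
orthonormal, and $X'$ and $Z$ are orthogonal to $\partial_t$. We have
\begin{gather*}
k_B(X,Z)=-\frac{F''}{F}\,x_0^2+\frac{1-F'^2}{F^2}\,|X'|^2,\\
\sigma_1=x_0\,\partial_t\otimes LZ+\big(X'\otimes LZ-Z\otimes LX'\big).
\end{gather*}
The two summands of $\sigma_1$ have squared norms at most $c^2F^2x_0^2/r^2$ and
$2c^2F^2|X'|^2/r^2$. The corresponding eigenvalues of $\hess_\varphi$ are $\varphi''$ and
$\varphi'F'/F$. Write $y_-=\max(-y,0)$. When $|\nabla r|\leq1$, Lemma~\ref{L:warp} with
$C=0$ and~\eqref{E:hess} give
\begin{equation}\label{E:flat}
k\geq k_B(X,Z)-c^2F^2(\varphi'')_-\,x_0^2-2c^2F(\varphi'F')_-|X'|^2-3c^2\Phi^2r_0^2.
\end{equation}

If $\varphi''<0$, then $F'\leq-\nu$, so $F\leq\eta$ and $|\varphi''|\leq2\Phi|F''|/\nu$.
By~\eqref{E:constants},
$$c^2F^2(\varphi'')_-\leq-\frac{F''}{2F}.$$
If $\varphi'F'<0$, then $-2\nu\leq F'<0$. Again by~\eqref{E:constants},
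$$2c^2F(\varphi'F')_-\leq4c^2\Phi\nu\leq\frac14\leq\frac{1-F'^2}{2F^2}.$$
Thus $k\geq\frac12k_B(X,Z)-3c^2\Phi^2r_0^2$, which is positive for small $r_0$. Replacing
$\varphi$ by $\lambda\varphi$ only improves these bounds.
\end{proof}

Outside of the band, $G_s=G_0$. The two claims and O'Neill's formula therefore show that
every $g_s$ has positive curvature.

\begin{claim}\label{C:round}
The metric $g_0$ is joined to the round metric through metrics of positive curvature.
\end{claim}

\begin{proof}[Proof of Claim~\ref{C:round}]
First let $\lambda$ decrease from $1$ to $0$ in Claim~\ref{C:flat}. We arrive at the
quotient of a Riemannian product $B\times S^3(r_0)$, which is a Cheeger deformation of
$g_B$~\cite{Ch}. Such a quotient has positive curvature for every radius $r_0$, because
planes orthogonal to the orbits project injectively to $B$. It depends smoothly on
$r_0^{-2}\in[0,\infty)$, and it equals $g_B$ when $r_0^{-2}=0$. Now rescale $g_B$ so that
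$T=\pi$, and interpolate linearly between $F$ and $\sin$. The warping functions which give
smooth metrics with $-F''/F>0$ on $[0,\pi]$ form a convex set, and all of these metrics
have positive curvature.
\end{proof}

We travel from the round metric to $g_0$ by Claim~\ref{C:round}, and from $g_0$ to
$f^*g_0$ by~\eqref{E:ends}. We then follow the pull-back of the first path in reverse.
After reparametrization, this is the required smooth path.
\end{proof}


\section{Closing up a path of metrics}

Letting the cross-section of a long neck vary slowly is a familiar technique for scalar and
Ricci curvature~\cite{GL,CN}. In this section we use it for sectional curvature, near the
tip of a thin sphere. Let $\psi$ denote the angle on $S^1=\partial D^2$.

\begin{definition}
Let $Y$ be a closed manifold of dimension $n-1\geq2$. A \emph{datum} on $Y$ consists of:
\begin{enumerate}
\item a smooth path $g_s$, $0\leq s\leq1$, of positively curved metrics on $Y$;
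\item an isometry $\iota$ from $(Y,g_1)$ to the unit sphere $S^{n-1}$;
\item a smooth loop $\gamma(\psi)$ in the isometry group of $(Y,g_0)$.
\end{enumerate}
The manifold of the datum is $E=(D^n\times S^1)\cup(Y\times D^2)$, where
$(y,\psi)\in Y\times\partial D^2$ is glued to $(\iota(\gamma(\psi)^{-1}y),\psi)$.
\end{definition}

Suppose that $\gamma$ is a free circle action on $Y$. Then the circle acts freely on $E$,
by rotating the second factor of $D^n\times S^1$ and acting diagonally on $Y\times D^2$.
The orbit space is
\begin{equation}\label{E:M}
M=D^n\cup_\iota(Y\times_{S^1}D^2).
\end{equation}
For the Hopf action on $Y=S^{2l-1}$ and $\iota=\mathrm{id}$, this is $\CP^l$.

\begin{prop}\label{P:neck}
For every datum and every $\eps\in(0,1)$, the manifold $E$ admits a metric with
$\sec\geq1-\eps$. If $\gamma$ is a free circle action, then the metric is invariant, and
the quotient $M$ has $\sec\geq1-\eps$ and $\diam(M)>\pi/2-\eps$.
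\end{prop}

\begin{proof}
Choose $\kappa>0$ with $\sec(g_s)\geq\kappa$ for all $s$. Set $t_*=\eps/4$, and for
$t_*<t\leq\pi/2$ define
$$a(t)=\delta\sqrt{\sin^2t-\sin^2t_*},\qquad b(t)=\cos t,\qquad \rho=t-t_*.$$
The small number $\delta$ will be chosen last. Differentiation gives
\begin{equation}\label{E:a}
-\frac{a''}{a}=1+\frac{\sin^2t_*\cos^2t_*}{(\sin^2t-\sin^2t_*)^2},\qquad
-\frac{a'b'}{ab}=\frac{\sin^2t}{\sin^2t-\sin^2t_*}.
\end{equation}
Both quantities are at least $1$. As $\rho\to0$, we have $\rho a'/a\to1/2$ and
$-\rho^2a''/a\to1/4$. Hence we can fix $t_1=t_*+\rho_1$, with
$0<\rho_1\leq\min(t_*,\frac14\tan t_*)$, so that
\begin{equation}\label{E:tip}
\frac1{3\rho}\leq\frac{a'}{a}\leq\frac1\rho,\qquad -\frac{a''}{a}\geq\frac1{5\rho^2}
\qquad\text{for }t_*<t\leq t_1.
\end{equation}
We build the metric in three pieces.

\medskip\noindent\emph{The outer piece.}
Regard $D^2$ as the region $t_1\leq t\leq\pi/2$ of the unit sphere $dt^2+b^2d\psi^2$. The
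function $a$ is smooth on it, and $-\hess_a/a\geq1$ by~\eqref{E:a}. Away from the center of
$D^2$, use $x=\gamma(\psi)^{-1}y$ as the coordinate on $Y$. Let $\xi_\psi$ be the Killing
field $\gamma(\psi)^{-1}\gamma'(\psi)$. Choose a function $\lambda(t)$ which equals $0$
near $t_1$ and equals $1$ for $t\geq1$. Give $Y\times D^2$ the metric
\begin{equation}\label{E:outer}
dt^2+b^2d\psi^2+a^2\,\big|dx+\lambda(t)\,\xi_\psi(x)\,d\psi\big|_{g_0}^2.
\end{equation}
For $t\geq1$ the last term is $a^2|dy|^2_{g_0}$, so the metric is smooth at $t=\pi/2$. It
is a warped connection metric with $r=a\leq\delta$. Neither the connection nor
$\nabla\log a$ depends on $\delta$, and $|\nabla a|=O(\delta)$. Apply Lemma~\ref{L:warp},
together with $|\sigma_0||\sigma_2|\leq a|\sigma_0|^2+a^{-1}|\sigma_2|^2$. We obtain
$$k\geq(1-O(\delta))\big(|\sigma_0|^2+|\sigma_1|^2\big)
   +\frac{\kappa-O(\delta)}{a^2}\,|\sigma_2|^2.$$
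So $\sec\geq1-\eps$ on this piece when $\delta$ is small.

\medskip\noindent\emph{The neck.}
Given $\mu\in(0,1)$, there are a number $t_0\in(t_*,t_1)$ and a smooth function
$s:[t_0,t_1]\to[0,1]$, equal to $1$ near $t_0$ and to $0$ near $t_1$, with
$$|s'|\leq\mu/\rho,\qquad |s''|\leq\mu/\rho^2.$$
Indeed, one can take a slowly varying function of $\log\rho$. On $[t_0,t_1]\times Y$,
consider the metric
$$g_N=dt^2+a^2g_{s(t)}.$$
In the following estimates, the constants depend only on the path $g_s$. The shape operator
of a level set of $t$ is
$$S=\frac{a'}{a}\,I+\frac{s'}{2}\,g_s^{-1}\partial_sg_s=\frac{a'}{a}\,I+O(\mu/\rho).$$
By the Riccati equation,
$R(\cdot,\partial_t)\partial_t=-(a''/a)I+O(\mu/\rho^2)$. By the Gauss equation, planes
tangent to a level set have curvature at least $\kappa/a^2-O(\rho^{-2})$. By the Codazzi
equation, the components of $R$ with exactly one argument $\partial_t$ are
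$O(\mu/(a\rho))$ on unit vectors. For small $\mu$, it follows from~\eqref{E:tip} that
$S\geq1/(4\rho)$ and $R(\cdot,\partial_t)\partial_t\geq1/(6\rho^2)$.

Any plane has an orthonormal basis $x_0\partial_t+X',\,Z$, with $X'$ and $Z$ tangent to the
level set. For some constant $C'$, its curvature is at least
\begin{multline*}
\frac{x_0^2}{6\rho^2}+\Big(\frac{\kappa}{a^2}-\frac{C'}{\rho^2}\Big)|X'|^2
  -\frac{C'\mu}{a\rho}\,|x_0||X'|\\
\geq\frac{x_0^2}{12\rho^2}
  +\Big(\frac{\kappa-3C'^2\mu^2}{a^2}-\frac{C'}{\rho^2}\Big)|X'|^2.
\end{multline*}
Fix $\mu$ so that also $3C'^2\mu^2\leq\kappa/2$, and then fix $t_0$ and $s$. Since
$\rho\leq1/4$, the metric $g_N$ has $\sec\geq1$ once $\delta$ is small.

The neck is the warped product $g_N+b^2d\psi^2$, which agrees with~\eqref{E:outer} near
$t_1$. The operator $-\hess_b/b$ has eigenvalue $1$ on $\partial_t$, and on the level sets
it equals $\tan t\cdot S\geq\tan t_*/(4\rho)\geq1$. So the neck has $\sec\geq1$.

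\medskip\noindent\emph{The cap.}
Near $t_0$, the isometry $\iota$ identifies the metric with the doubly warped product
$dt^2+a^2g_{S^{n-1}}+b^2d\psi^2$. The curvature operator of such a metric has the
eigenvalues
\begin{equation}\label{E:four}
-\frac{a''}{a},\qquad-\frac{b''}{b},\qquad\frac{1-a'^2}{a^2},\qquad-\frac{a'b'}{ab}.
\end{equation}
Both $a(t_0)$ and $a'(t_0)$ are positive and $O(\delta)$. Close up with $D^n\times S^1$,
using a radial coordinate $\tau\in[0,\tau_0]$ and the functions
$$a=\frac{\sin m\tau}{m},\qquad
  b=\cos t_0+\frac{\sin t_0}{2\tau_0}\,(\tau_0^2-\tau^2).$$
Here $m$ and $\tau_0<\pi/(2m)$ are determined by requiring $a$ to be $C^1$ at the junction.
The function $b$ is then $C^1$ as well. As $\delta\to0$ we have $m\to\infty$ and
$\tau_0\to0$, so the first three quantities in~\eqref{E:four} tend to infinity on the cap.
Since $m\tau\cot m\tau$ is decreasing, the fourth is at least
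$$\frac{\sin t_0}{b}\cdot\frac{a'(t_0)}{a(t_0)}\geq\frac43\cdot\frac{\cos t_0}{b},$$
by~\eqref{E:tip}. This exceeds $1$ for small $\delta$.

It remains to mollify $a$ and $b$ in a small interval around the junction. This changes the
functions and their first derivatives arbitrarily little, and it keeps each second
derivative arbitrarily close to the interval between its two one-sided values. Hence the
quantities~\eqref{E:four} remain at least $1-\eps$. We now have the required metric on $E$.

If $\gamma$ is a circle action, then $\xi_\psi$ does not depend on $\psi$, so the metric is
invariant. By O'Neill's formula, $\sec\geq1-\eps$ on $M$. The function $t$ descends to the
outer piece of $M$ and has unit gradient, so $\diam(M)\geq\pi/2-t_1>\pi/2-\eps$.
\end{proof}

In order to use $E$ as the manifold $Y$ of a new datum, we need one more observation.

\begin{lem}\label{L:again}
Suppose that $(Y,g_0)$ is the unit sphere $S^{n-1}$, and that $\gamma$ is a null-homotopic
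loop in $SO(n)$. Then the metric of Proposition~\ref{P:neck} can be chosen so that it is
joined, through positively curved metrics on $E$, to a metric of constant curvature $1$. In
particular, $E$ is diffeomorphic to $S^{n+1}$.
\end{lem}

\begin{proof}
We deform the datum in two stages. First contract $\gamma$ smoothly to the constant loop at
the identity. Then replace $g_s$ by $g_{v+(1-v)s}$, and let $v$ increase from $0$ to $1$.
The isometry $\iota$ is unchanged throughout. These data form a compact family, so one
choice of $t_1,\lambda,\mu,t_0,s,\delta$, and of the mollified functions $a$ and $b$, works
for all of them. In each stage we obtain a smooth bundle over an interval, with positively
curved metrics on the fibers. Trivializing these bundles gives a path of positively curved
metrics on $E$.

At the end of this path, both the loop and the path $g_s$ are constant. The metric is then
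isometric to a doubly warped product $d\tau^2+a^2g_{S^{n-1}}+b^2d\psi^2$ on $S^{n+1}$.
Rescale it so that $\tau\in[0,\pi/2]$. By~\eqref{E:four} and the boundary conditions on $a$
and $b$, such a metric has positive curvature exactly when $-a''/a$ and $-b''/b$ are
positive on the closed interval. This is a convex condition, so we may interpolate linearly
between $(a,b)$ and $(\sin,\cos)$.
\end{proof}


\section{Proofs of Theorems A and B}

We first record what Theorem C contributes.

\begin{lem}\label{L:sum}
Suppose that $n=8$ and $\Sigma\in\Theta_8$, or that $n=10$ and
$\Sigma\in\Z_3\subset\Theta_{10}$. If a datum in which $\gamma$ is a free circle action has
orbit space $M^n$, then there is a datum with the same $(Y,g_0,\gamma)$ whose orbit space
is $M\#\Sigma$.
\end{lem}

\begin{proof}
Identify $S^{n-1}$ isometrically with $S(W_n)$, and let $f_\theta$ be one of the
diffeomorphisms in Lemma~\ref{L:twist}. The representation $W_n$ has a nonzero fixed
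vector, so Theorem C gives a path from the round metric to its pull-back under $f_\theta$.
Pull this path back by $\iota$, and append it to $g_s$. The new path ends at a metric for
which $f_\theta\circ\iota$ is an isometry onto the unit sphere. Using $f_\theta\circ\iota$
in place of $\iota$ in~\eqref{E:M} changes $M$ by the connected sum with the twisted sphere
of $f_\theta$, up to orientation. Every $\Sigma$ in the statement arises in this way.
\end{proof}

We will use Kawakubo's theorem~\cite{Ka} in the following form: for $l=4,5$ and
$0\neq\Sigma\in\Theta_{2l}$, the manifold $\CP^l\#\Sigma$ is not diffeomorphic to $\CP^l$.
He states this for orientation-preserving diffeomorphisms. The distinction does not matter,
because $\CP^4$ has nonzero signature and complex conjugation reverses the orientation of
$\CP^5$.

\begin{proof}[Proof of Theorem B]
Start from the datum on $S^7$ which consists of the constant round path, the identity map,
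and the Hopf action. Its orbit space is $\CP^4$. By Lemma~\ref{L:sum}, there is a datum
with the same $g_0$ and $\gamma$ whose orbit space is
$$N=\CP^4\#\Sigma^8.$$
By Proposition~\ref{P:neck}, its manifold $E$ has a positively curved metric which is
invariant under the free circle action. The Hopf loop is a product of four rotations of
coordinate planes, so it is trivial in $\pi_1(SO(8))=\Z_2$. By Lemma~\ref{L:again}, $E$ is
diffeomorphic to $S^9$. The action is not conjugate to a linear one, because $N$ is not
diffeomorphic to $\CP^4$.
\end{proof}

For Theorem A we need some smoothing theory~\cite[Essays IV and V]{KS}. On a smooth
manifold $X$ of dimension at least $5$, the concordance classes of smooth structures form
the abelian group $[X,\TO]$, and concordant structures are diffeomorphic. This description
is compatible with restriction to open sets, and with pulling a structure back to the total
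space of a vector bundle. One has $\pi_i(\TO)=0$ for $i=2,4,6$, and $\pi_i(\TO)=\Theta_i$
for $i\geq7$. Two structures on a closed oriented $n$-manifold which are concordant away
from a point differ by the connected sum with an element of $\Theta_n$.

\begin{proof}[Proof of Theorem A]
It suffices to show that $M$ is the orbit space of a datum in which $\gamma$ is a free
circle action. The metrics are then obtained from Proposition~\ref{P:neck} by rescaling.

The complement of a point in $\CP^4$ is homotopy equivalent to $\CP^3$, and
$[\CP^3,\TO]=0$. So a smooth manifold homeomorphic to $\CP^4$ is diffeomorphic to $\CP^4$
or to $N$. We have already realized both of these as orbit spaces. We also see that
$[\CP^4,\TO]$ has two elements, and that any homeomorphism $N\to\CP^4$ represents the
nonzero one.

We turn to $\CP^5$. Let $E\to N$ be the circle bundle from the proof of Theorem B. By
Lemma~\ref{L:again}, its invariant metric is the initial point of a path of positively
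curved metrics which ends at a metric of constant curvature $1$. Together with the circle
action, this path gives a datum on $Y=E$. Let
$$M'=D^{10}\cup(E\times_{S^1}D^2)$$
be its orbit space. Since $E$ is a sphere, the Euler class of $E\to N$ generates
$H^2(N;\Z)$. Hence a homeomorphism $N\to\CP^4$, composed with complex conjugation if
necessary, lifts to an isomorphism from the disk bundle $E\times_{S^1}D^2$ to the normal
disk bundle of $\CP^4$ in $\CP^5$. Coning over the boundary extends this to a homeomorphism
$M'\to\CP^5$.

The complement $U$ of a point in $\CP^5$ is a line bundle over $\CP^4$, so
$[U,\TO]=[\CP^4,\TO]$ has two elements. The standard structure restricts to the zero
element. The structure $M'$ restricts to the pull-back of the structure $N$, which is the
other element. Therefore every smooth manifold $M$ homeomorphic to $\CP^5$ is diffeomorphic
to $M_0\#\Sigma$, where $M_0$ is either $\CP^5$ or $M'$, and $\Sigma\in\Theta_{10}$.

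These manifolds are spin. Both choices of $M_0$ are orbit spaces of data, so they have
positive curvature, and $\alpha(M_0)=0$ by~\cite{Hi}. Since $\alpha$ is additive under
connected sums, $\alpha(M)=\alpha(\Sigma)$. The homomorphism
$\alpha:\Theta_{10}=\Z_6\to\Z_2$ is onto, by results of Milnor and Adams
(see~\cite[Chapter II, \S7]{LM}), so its kernel is $\Z_3$. Thus $\alpha(M)=0$ implies that
$\Sigma\in\Z_3$. By Lemma~\ref{L:sum}, $M$ is then the orbit space of a datum, as required.
\end{proof}


\end{document}
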